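\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\I}{\mathbb I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\ini}{{\rm in}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\mo}[1]{\langle #1\rangle}
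\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}

\begin{document}

\title[Rigid bodies in a compressible fluid with Navier slip]{Global motion of rigid bodies in a compressible fluid with Navier-slip boundary conditions for $\gamma>9/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many rigid bodies in a bounded three-dimensional container filled with a viscous isentropic compressible fluid. The Navier-slip condition is imposed on the bodies and on the wall. We prove that a finite energy weak solution exists for all times, whether or not collisions occur, for every adiabatic exponent $\gamma>9/8$. The known result for this system requires $\gamma>3/2$ and stops before the first collision. The main tool is a local bound for the momentum in $L^2_tH^{-\sigma}_x$, $\sigma>11/(8\gamma+2)$, valid up to the moving boundary. The range $1<\gamma\le 9/8$ is left open.
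\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded $C^2$ domain which contains $N\ge0$ rigid bodies and is otherwise filled with a viscous compressible fluid. Initially the bodies occupy $C^2$ domains $\cS_1(0),\dots,\cS_N(0)\Subset\Omega$ with pairwise disjoint closures. At time $t$, body $i$ occupies $\cS_i(t)=\eta_i(t)\cS_i(0)$, where
\[
\eta_i(t)y=h_i(t)+O_i(t)(y-h_i(0)),\qquad O_i(t)\in SO(3),\quad O_i(0)=\I,
\]
and $h_i$ is its centre of mass. Its velocity and its density are given by
\[
U_i(t,x)=(\partial_t\eta_i)(\eta_i^{-1}x)=h_i'(t)+\omega_i(t)\times(x-h_i(t)),\qquad \rho_i(t,\eta_i(t)y)=\rho_i^\ini(y).
\]
We write $m_i$ for its mass and $J_i(t)$ for its inertia matrix. The wall is treated as one more solid: $\cS_0=\R^3\setminus\ov\Omega$, $\eta_0={\rm id}$, $U_0=0$. The fluid fills $\cF(t)=\R^3\setminus\bigcup_{i\ge0}\ov{\cS_i(t)}$. Its density $\rho$, its velocity $u$ and the bodies obey
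\begin{align}
&\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)-\dv\bS(u)+\nabla p(\rho)=\rho g_\cF\quad\text{in }\cF(t),\label{eq:fluid}\\
&m_ih_i''=-\int_{\partial\cS_i(t)}(\bS(u)-p\I)\nu+\int_{\cS_i(t)}\rho_ig_\cS,\\
&(J_i\omega_i)'=-\int_{\partial\cS_i(t)}(x-h_i)\times(\bS(u)-p\I)\nu+\int_{\cS_i(t)}(x-h_i)\times\rho_ig_\cS,
\end{align}
for $1\le i\le N$, with the boundary conditions
\begin{equation}
(u-U_i)\cdot\nu=0,\qquad (\bS(u)\nu)\times\nu=-\alpha(u-U_i)\times\nu\quad\text{on }\partial\cS_i(t),\quad 0\le i\le N,
\end{equation}
and the initial conditions
\begin{equation}\label{eq:init}
\rho(0)=\rho^\ini,\qquad (\rho u)(0)=q^\ini,\qquad U_i(0)=U_i^\ini .
\end{equation}
Here $\nu$ is the unit normal pointing into the solid, $\alpha>0$ is the friction coefficient, and
\[
p(\rho)=a\rho^\gamma,\qquad \bS(u)=2\mu\mathbb D(u)+\lambda(\dv u)\I,\qquad a>0,\quad\mu>0,\quad 2\mu+3\lambda\ge0,
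\]
with $\mathbb D(u)=\sym\nabla u$. Our conventions are $\bA:\nabla\phi=\sum\bA_{kl}\partial_l\phi_k$ and $(\dv\bA)_k=\sum\partial_l\bA_{kl}$.

\subsection{Weak formulation}
A \emph{motion} is a family $(\eta_i)$ as above, locally Lipschitz on $[0,\infty)$, such that the open sets $\cS_0,\cS_1(t),\dots,\cS_N(t)$ are pairwise disjoint for every $t$. Their boundaries may touch. We set
\[
\cQ=\{(t,x):t\ge0,\ x\in\cF(t)\},\qquad
\cC=\{(t,x):x\in\partial\cS_i(t)\cap\partial\cS_j(t)\text{ for some }i\ne j\},
\]
and $\cQ_T=\cQ\cap\{t<T\}$. Let $\Gamma_i(t)$ be the set of $x\in\partial\cS_i(t)$ with $(t,x)\notin\cC$. The set $\cQ$ is relatively open in $[0,\infty)\times\R^3$, so functions in $C_c^\infty(\cQ)$ need not vanish at $t=0$.

Let $\cR$ be the space of rigid velocity fields. A \emph{test pair} $(\phi,\xi)$ consists of compactly supported Lipschitz maps $\phi:[0,\infty)\times\R^3\to\R^3$ and $\xi_1,\dots,\xi_N:[0,\infty)\to\cR$. With $\xi_0=0$, we require that
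\begin{itemize}
\item $(\phi-\xi_i)\cdot\nu=0$ on $\partial\cS_i(t)$ for $0\le i\le N$;
\item $\phi=\xi_i=\xi_j$ in a space-time neighbourhood of every point at which $\cS_i$ touches $\cS_j$.
\end{itemize}
Multiplying the momentum equations by a test pair leads to
\begin{multline}\label{eq:weak}
\iint_\cQ\big(\rho u\cdot\partial_t\phi+\rho u\otimes u:\nabla\phi+p(\rho)\dv\phi-\bS(u):\nabla\phi+\rho g_\cF\cdot\phi\big)+\int_{\cF(0)}q^\ini\cdot\phi(0)+\mathcal I(\xi)\\
=\alpha\sum_{i\ge0}\int_0^\infty\!\!\int_{\Gamma_i(t)}(u-U_i)\cdot(\phi-\xi_i),
\end{multline}
where
\[
\mathcal I(\xi)=\sum_{i\ge1}\Big[\int_0^\infty\!\!\int_{\cS_i(t)}\rho_i(U_i\cdot\partial_t\xi_i+g_\cS\cdot\xi_i)+\int_{\cS_i(0)}\rho_i^\ini U_i^\ini\cdot\xi_i(0)\Big].
\]
The energy and the work of the forces are
\[
E(t)=\int\Big(\frac{\rho|u|^2}2+\frac{a\rho^\gamma}{\gamma-1}\Big)+\sum_{i\ge1}\int_{\cS_i(t)}\frac{\rho_i|U_i|^2}2,\qquad
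\mathcal P(t)=\int_0^t\Big(\int\rho g_\cF\cdot u+\sum_{i\ge1}\int_{\cS_i}\rho_ig_\cS\cdot U_i\Big),
\]
and $E^\ini$ is the energy of the initial data. Finally, $\mathcal B$ is the class of all $b\in C([0,\infty))\cap C^1((0,\infty))$ that are constant for large arguments and satisfy $b(0)=0$ and $zb'(z)\to0$ as $z\to0$.

\begin{definition}\label{def}
A motion and a pair $(\rho,u)$, extended by zero outside $\cQ$, form a finite energy weak solution of \eqref{eq:fluid}--\eqref{eq:init} on $[0,\infty)$ if the following holds.
\begin{itemize}
\item For every $T$ we have $0\le\rho\in L^\infty(0,T;L^\gamma)$, $\rho|u|^2\in L^\infty(0,T;L^1)$ and $u,\nabla u\in L^2(\cQ_T)$, the gradient being taken in $\cF(t)$. Moreover $(u-U_i)\cdot\nu=0$ on $\Gamma_i(t)$ for a.e.\ $t$.
\item For $b(z)=z$ and for all $b\in\mathcal B$,
\begin{equation}\label{eq:ren}
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0,\qquad b(\rho)|_{t=0}=b(\rho^\ini),
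\end{equation}
with test functions in $C_c^\infty([0,\infty)\times\R^3)$.
\item Identity \eqref{eq:weak} holds for every test pair.
\item For a.e.\ $t>0$,
\begin{equation}\label{eq:energy}
E(t)+\iint_{\cQ_t}\bS(u):\nabla u+\alpha\sum_{i\ge0}\int_0^t\!\!\int_{\Gamma_i}|u-U_i|^2\le E^\ini+\mathcal P(t).
\end{equation}
\end{itemize}
\end{definition}

\begin{remark}
On a compact time interval without contact, the second condition on test pairs is void and $u$ has an extension in $L^2_tH^1(\Omega)$. For $N=1$ we then recover the formulation of \cite{NRRS}. Unbounded functions $b$ are obtained in \eqref{eq:ren} by truncation whenever the terms are integrable. At a contact, the two solids are tested with the same rigid field, as in the no-slip theory \cite{F03,SST}. Contact forces therefore drop out, and the definition prescribes neither an impact law nor a law for sliding contact.
\end{remark}

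\subsection{Discussion and main result}
For an incompressible fluid with slip on the body and on the wall, G\'erard-Varet and Hillairet \cite{GH} constructed weak solutions up to the first collision. Chemetov and Ne\v casov\'a \cite{CN} obtained global solutions when the wall carries the no-slip condition. Collisions are a real issue when both surfaces allow slip, see \cite{GHW}.

For a compressible fluid with no-slip conditions, existence up to collision is due to Desjardins and Esteban \cite{DE}, and global existence for $\gamma>3/2$ to Feireisl \cite{F03}. The work closest to the present one is that of Ne\v casov\'a, Ramaswamy, Roy and Schl\"omerkemper \cite{NRRS}. They treat \eqref{eq:fluid}--\eqref{eq:init} with one body, $C^{2+\kappa}$ boundaries and $\gamma>3/2$, as long as the body stays away from the wall. Several bodies, with no slip on the wall, are considered in \cite{NRRS2}.

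The restriction $\gamma>3/2$ comes from the theory of a fluid without bodies \cite{Li,F01,FNP}. Hong, Peng and Zhu \cite{HPZ} recently lowered it to $\gamma>4/3$ on the torus, using a test field built from barycentric optimal transport. They remark that their argument adapts to the whole space and to fixed smooth domains. Liu and Zhang \cite{LZ} construct weak solutions in $\R^3$ by deducing compactness from fractional bounds on the momentum. Section \ref{ss:comp} follows the same principle. We claim no priority for that principle, and we make no comparison with the exponents in \cite{LZ}. To our knowledge, neither the range $\gamma\le3/2$ nor the continuation beyond collisions has been obtained for \eqref{eq:fluid}--\eqref{eq:init}.

The difficulties, and the way we meet them, are as follows.
\begin{itemize}
\item For $\gamma\le3/2$ the kinetic energy may concentrate. Serre's compensated integrability \cite{Se} controls positive tensors whose divergence is a measure, but the viscous stress is only in $L^2$. We first integrate the momentum equation along the lines $x=y+Vt$. For a suitable $V$ this gains half a derivative on the viscous stress, by the mechanism of velocity averaging \cite{GLPS}. Serre's argument then works with a logarithmic loss. Combined with the continuity equation along the same lines, it gives Proposition \ref{prop:key}, whose proof is independent of the rest of the paper. Integral transforms of the equations were used in two dimensions by Plotnikov and Weigant \cite{PW}.
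\item Test functions do not vanish on a slip boundary, so the estimate is needed up to the moving boundary. We flatten the boundary and reflect the solution. No bound on the acceleration of the bodies is required.
\item At a contact the fluid domain has cusps. The friction term and an identity from \cite{Gr} give a Korn inequality that is uniform in the position of the bodies.
\item The approximate bodies are kept apart by a short-range potential. Impermeability is penalized as in \cite{FKNNS}, and an absorption term removes the fluid that enters the solids.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\gamma>9/8$, and let $g_\cF,g_\cS\in L^\infty((0,T)\times\Omega)$ for every $T$. Assume that
\[
0\le\rho^\ini\in L^\gamma(\cF(0)),\qquad q^\ini=0\text{ on }\{\rho^\ini=0\},\qquad |q^\ini|^2/\rho^\ini\in L^1(\{\rho^\ini>0\}),
\]
and that $0<\rho_i^\ini\in L^\infty(\cS_i(0))$ and $U_i^\ini\in\cR$ for $1\le i\le N$. Then \eqref{eq:fluid}--\eqref{eq:init} has a finite energy weak solution on $[0,\infty)$. No contact occurs before a time $T_*>0$ that depends only on the data.
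\end{theorem}

The natural goal is the whole range $\gamma>1$, and we do not reach it. The assumption $\gamma>9/8$ is used only to have $11/(8\gamma+2)<1$ in Proposition \ref{prop:key}. We do not claim that it is optimal.

Section \ref{s:approx} sets up the approximate problems, and Section \ref{s:geom} collects facts about the moving domain. The approximate problems are solved in Section \ref{s:exist}. Section \ref{s:main} contains the momentum estimate and the last limit. We pass to subsequences without relabelling, using a diagonal argument in $T$, and a bar over a function denotes a weak limit. We fix a radial mollifier $\theta$ supported in the unit ball which is the square of a smooth function, so that $|\nabla\theta|\le C\sqrt\theta$. We write $\theta_r=r^{-3}\theta(\cdot/r)$ and $\mo f_r=\theta_r*f$, with convolution in space only.

\section{Approximate solutions}\label{s:approx}

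There are three parameters. The parameter $\delta$ governs an artificial pressure, an extra viscosity and a repulsion between the solids. The parameter $\eps$ governs the diffusion of mass and the penalization of the solids. The third is the dimension in a Faedo--Galerkin scheme, see Section \ref{ss:gal}.

We begin with the $\delta$-level. Let $\beta=\max\{8,\gamma\}$, and let $\delta\in(0,1)$ be smaller than all initial distances between solids. Put
\[
p_\delta(z)=az^\gamma+\delta(z^2+z^\beta),\qquad H_\delta(z)=\frac{az^\gamma}{\gamma-1}+\delta\Big(z^2+\frac{z^\beta}{\beta-1}\Big),\qquad \bS_\delta(u)=\bS(u)+\delta\nabla u .
\]
With $w_\delta(s)=(1/s-1/\delta)_+^5$, the repulsive potential and its variation are
\begin{align*}
\cW&=\sum_{0\le i<j\le N}\int_{\partial\cS_i}\int_{\partial\cS_j}w_\delta(|x-y|),\\
\cW'[\xi]&=\sum_{0\le i<j\le N}\int_{\partial\cS_i}\int_{\partial\cS_j}w_\delta'(|x-y|)\frac{x-y}{|x-y|}\cdot(\xi_i(x)-\xi_j(y)).
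\end{align*}
Then $\cW(0)=0$ and $\frac d{dt}\cW=\cW'[U]$. The $(i,j)$ term of $\cW'[\xi]$ vanishes if $\xi_i=\xi_j$, and also if the two solids are at distance at least $\delta$. If two boundaries are at a small distance $d$, then $\cW\ge cd^4d^{-5}$. Hence a bound on $\cW$ keeps the solids a positive distance apart, depending on $\delta$.

Choose $\rho_\delta^\ini\ge0$ and $u^\ini_\delta$ in $C_c^\infty(\cF(0))$ such that, as $\delta\to0$,
\[
\rho_\delta^\ini\to\rho^\ini\text{ in }L^\gamma,\qquad \sqrt{\rho_\delta^\ini}\,u_\delta^\ini\to q^\ini/\sqrt{\rho^\ini}\text{ in }L^2,\qquad \delta\int\big((\rho_\delta^\ini)^2+(\rho_\delta^\ini)^\beta\big)\to0 .
\]
This is possible by the density of $C_c^\infty(\cF(0))$ in $L^\gamma$ and in $L^2(\rho^\ini dx)$, and a diagonal choice. Let $E_\delta$ be the energy $E$ with $H_\delta(\rho)$ in place of $a\rho^\gamma/(\gamma-1)$ and with $\cW$ added. Its initial value tends to $E^\ini$.

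\begin{proposition}\label{prop:delta}
There is a motion without contact and a pair $(\rho,u)$ that satisfy Definition \ref{def} with the following changes. The data are $\rho_\delta^\ini$ and $\rho_\delta^\ini u_\delta^\ini$. The quantities $p,\bS,E$ are replaced by $p_\delta,\bS_\delta,E_\delta$. The term $\int_0^\infty\cW'[\xi]\,dt$ is added to the right-hand side of \eqref{eq:weak}.
\end{proposition}

The $\eps$-level is posed on a torus $\T$, obtained from a cube that contains $\ov\Omega$ in its interior. Let $\chi$ be the indicator function of $\T\setminus\cF(t)$, and extend $g_\cF$ by zero. The continuity equation is
\begin{equation}\label{eq:conteps}
\partial_t\rho+\dv j=-\eps^{-1}\chi\rho,\qquad j=\rho u-\eps\nabla\rho,\qquad \rho(0)=\rho_\delta^\ini+\eps .
\end{equation}
The momentum equation is
\begin{multline}\label{eq:momeps}
\int_0^\infty\!\!\int_\T\big(\rho u\cdot\partial_t\phi+u\otimes j:\nabla\phi+p_\delta(\rho)\dv\phi+\rho g_\cF\cdot\phi-\eps^{-1}\chi\rho u\cdot\phi\big)+\int_\T\rho(0)u_\delta^\ini\cdot\phi(0)+\mathcal I(\xi)\\
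=\int_0^\infty\big(\cA(u,U;\phi,\xi)+\cW'[\xi]\big),
\end{multline}
for all Lipschitz $(\phi,\xi)$ with compact support in time and with no boundary constraint. Here
\begin{multline*}
\cA(u,U;\phi,\xi)=\int_{\cF(t)}\bS_\delta(u):\nabla\phi+\sqrt\eps\int_\T(\nabla u:\nabla\phi+u\cdot\phi)\\
+\sum_{i\ge0}\int_{\partial\cS_i(t)}\Big(\alpha(u-U_i)\cdot(\phi-\xi_i)+\eps^{-1}[(u-U_i)\cdot\nu][(\phi-\xi_i)\cdot\nu]\Big).
\end{multline*}

\begin{proposition}\label{prop:eps}
For $0<\eps<1$ there are a motion without contact, a density $\rho\ge0$ and a velocity $u$ that solve \eqref{eq:conteps}--\eqref{eq:momeps}. For a.e.\ $t$, with the fluid integrals in $E_\delta$ and $\mathcal P$ taken over $\T$,
\begin{equation}\label{eq:eneps}
E_\delta(t)+\int_0^t\cA(u,U;u,U)+\int_0^t\!\!\int_\T\Big(2\delta\eps|\nabla\rho|^2+\frac\chi\eps\Big(\frac{\rho|u|^2}2+p_\delta(\rho)\Big)\Big)\le E_\delta(0)+\mathcal P(t).
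\end{equation}
Moreover, $B(z)=z\log z$ satisfies
\begin{equation}\label{eq:enteps}
\partial_tB(\rho)+\dv(B(\rho)u)+\rho\dv u\le\eps\Delta B(\rho),\qquad B(\rho)|_{t=0}=B(\rho(0)),
\end{equation}
with nonnegative test functions in $C_c^\infty(\cQ)$.
\end{proposition}

At both levels the mass does not increase. Gronwall's lemma therefore bounds the left-hand sides of the energy inequalities on every $[0,T]$ in terms of the initial mass and energy.

\section{Isometric propagators and the moving fluid domain}\label{s:geom}

Let $d_i(t,x)=\operatorname{dist}(x,\cS_i(t))$, so that $(\partial_t+U_i\cdot\nabla)d_i=0$. Since the boundaries are $C^2$, there is $r_0>0$ with the following properties. The function $d_i$ has bounded second derivatives in $x$ on $\{0<d_i<r_0\}$, and normal coordinates are valid there. Every point of $\ov{\cS_i}$ lies in a closed ball of radius $r_0$ contained in $\ov{\cS_i}$. In particular, exactly two solids meet at a contact point. We put $|U_i|=|h_i'|+|\omega_i|$ when a norm on $\cR$ is meant.

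\begin{lemma}\label{lem:korn}
Consider a position without contact and $u\in H^1(\cF)$. Then
\[
\|u\|_{L^2(\cF)}\le C\big(\|\nabla u\|_{L^2(\cF)}+\|u\|_{L^2(\partial\cF)}\big).
\]
If also $(u-U_i)\cdot\nu=0$ on $\partial\cS_i$ for all $i$, then
\[
\mu\int_\cF|\nabla u|^2\le\int_\cF\bS(u):\nabla u+C\sum_i\big(\|u-U_i\|^2_{L^2(\partial\cS_i)}+|U_i|^2\big).
\]
The constants do not depend on the position.
\end{lemma}

\begin{proof}
The first inequality is the divergence theorem for $x|u|^2$. For the second, let
\[
Q(v,w)=\int_\cF(\dv v\dv w-\nabla v:\nabla w^\top).
\]
Since $\bS(u):\nabla u\ge2\mu|\mathbb D(u)-\frac13(\dv u)\I|^2$, we have $\int\bS(u):\nabla u\ge\mu\int|\nabla u|^2-\mu Q(u,u)$. Take a smooth $w$ equal to $U_i$ near each $\partial\cS_i$, and put $v=u-w$. Then $Q(u,u)=Q(v,v)+Q(2v+w,w)$. As $v\cdot\nu=0$, the term $Q(v,v)$ equals, up to sign, the integral over $\partial\cF$ of the second fundamental form evaluated at $v$ \cite[Theorem 3.1.1.1]{Gr}. Integration by parts gives
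\[
Q(2v+w,w)=-\sum_i\int_{\partial\cS_i}\big(((2v+U_i)\cdot\nabla)U_i\big)\cdot\nu .
\]
Both terms have the required bound.
\end{proof}

The next lemma allows contacts.

\begin{lemma}\label{lem:ext}
Consider a motion and a field $u$ with $u,\nabla u\in L^2(\cQ_T)$ for all $T$ and $(u-U_i)\cdot\nu=0$ on $\Gamma_i(t)$. Let $f\in L^2(\cQ_T)$ and $c\in L^1(\cQ_T)$ for all $T$, and let $f^\ini\in L^1(\cF(0))$. Suppose that $\partial_tf+\dv(fu)\le c$, $f(0)=f^\ini$, holds with nonnegative test functions in $C_c^\infty(\cQ)$. Then it holds, after extension by zero, with nonnegative test functions in $C_c^\infty([0,\infty)\times\R^3)$. The same is true for equations.
\end{lemma}

\begin{proof}
Let $x\in\cF(t)$ with $\ell=d_i(t,x)\le r_0/4$, and write $x=y+\ell n$ with $y\in\partial\cS_i(t)$ and $n=\nabla d_i$. We claim that $[y,x]$ meets no $\ov{\cS_j}$ with $j\ne i$. Otherwise some $x'=y+\ell'n$, $0\le\ell'<\ell$, lies in a closed ball of radius $r_0$ and centre $o$ contained in $\ov{\cS_j}$. Since $B(y-r_0n,r_0)\subset\cS_i$, we have $|o-y+r_0n|\ge2r_0$. Thus
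\[
4r_0^2\le r_0^2+2(\ell'+r_0)(o-x')\cdot n+(\ell'+r_0)^2,
\]
which gives $(o-x')\cdot n>r_0/2$. Then $|o-x|^2\le r_0^2-(\ell-\ell')r_0+(\ell-\ell')^2<r_0^2$, so $x\in\cS_j$. This is a contradiction.

Hence $y\in\Gamma_i(t)$ and $(y,x]\subset\cF(t)$. Integrating along these segments, we get for $s\le r_0/4$
\[
\|(u-U_i)\cdot\nabla d_i\|_{L^2(\cF(t)\cap\{d_i<s\})}\le Cs\|\nabla(u-U_i)\|_{L^2(\cF(t))}.
\]
Multiply the test function by $\prod_i\vartheta(d_i/s)$, where $\vartheta\ge0$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. Since $(\partial_t+u\cdot\nabla)d_i=(u-U_i)\cdot\nabla d_i$, the extra terms are at most $C\sum_i\|f\|_{L^2(\cQ_T\cap\{d_i<s\})}$. This tends to zero with $s$.
\end{proof}

We also use the renormalization lemma of DiPerna and Lions \cite{DL}. If $0\le f\in L^2_{\rm loc}$, $u\in L^2_tH^1_{\rm loc}$ and $\partial_tf+\dv(fu)=c\in L^1_{\rm loc}$ in $\cQ$, then
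\begin{equation}\label{eq:DL}
\partial_tb(f)+\dv(b(f)u)+(fb'(f)-b(f))\dv u=b'(f)c\quad\text{in }\cQ,
\end{equation}
with the corresponding initial datum, for $b\in C^1$ with bounded derivative. For $c=0$ this extends to $b\in\mathcal B$ by using $b(z+s)-b(s)$ with $s\to0$. It extends to $b=B$ by truncation if $f\in L^\infty_tL^8$.

\begin{lemma}\label{lem:chart}
Every $y\in\partial\cS_i(0)$ has a neighbourhood with a $C^2$ diffeomorphism $\Phi$ onto a ball centred at $\Phi(y)=0$ such that $\cS_i(0)$ corresponds to $\{z_3<0\}$ and $(\nabla\Phi)\nu$ is parallel to $e_3$ on the boundary.
\end{lemma}

\begin{proof}
Let the solid be locally $\{y_3<f(y')\}$, and put $n=(-\nabla f,1)\in C^1$. With a mollifier $\vartheta$ on $\R^2$, define
\[
Y(z)=(z',f(z'))+z_3\int n(z'-z_3s)\vartheta(s)\,ds .
\]
After an integration by parts, each first derivative of the last term has the form $\int n(z'-z_3s)\tilde\vartheta(s)\,ds$ with $\tilde\vartheta\in C_c^\infty$. So $Y\in C^2$, and $\partial_3Y=n$ on $\{z_3=0\}$. Take $\Phi=Y^{-1}$.
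\end{proof}

The last lemma adapts a test pair to nearby motions. Transporting test functions by the propagators is also the starting point in \cite{GH,NRRS}.

\begin{lemma}\label{lem:test}
Let $(\eta_i^n)$ be motions with locally uniformly bounded velocities that converge locally uniformly to a motion $(\eta_i)$. Let $(\phi,\xi)$ be a test pair for the limit. Then there are uniformly Lipschitz fields $\phi_n$, supported near $[0,T]\times\ov\Omega$ for some $T$, with the following properties on $[0,\infty)\times\ov\Omega$ for large $n$.
\begin{enumerate}
\item $(\phi_n-\xi_i)\cdot\nu=0$ on $\partial\cS_i^n(t)$ and $\phi_n(0)=\phi(0)$. Moreover $\phi_n\to\phi$ uniformly and $\nabla\phi_n\to\nabla\phi$ in measure.
\item In a fixed neighbourhood of $\cC$ we have $\mathbb D(\phi_n)=0$, and $\phi_n=\xi_i$ on $\partial\cS_i^n(t)$.
\item $\partial_t\phi_n$ is a finite sum of products $a_n(t)\psi_n(t,x)$, where $a_n$ converges weakly-$*$ in $L^\infty$ and $\psi_n$ is bounded and converges in measure. The sum of the products of the limits is $\partial_t\phi$.
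\end{enumerate}
Furthermore, there is $d>0$ such that $\xi_i(t)=\xi_j(t)$ whenever $\operatorname{dist}(\cS_i(t),\cS_j(t))<d$.
\end{lemma}

\begin{proof}
The last statement follows by compactness, because rigid fields that agree on an open set coincide.

Let the pair vanish for $t\ge T$. Take a finite smooth partition of unity $(\zeta_m)$ near $[0,T]\times\ov\Omega$. We can arrange that each support either meets at most one of the sets $\{(t,x):x\in\ov{\cS_i(t)}\}$, or meets exactly two of them, say $i$ and $j$, and lies in a region where $\phi=\xi_i=\xi_j$. Let $i(m)$ be the index of a solid met by the support of $\zeta_m$, and let $i(m)=0$ if there is none. Then
\[
\phi=\sum_m\zeta_m\xi_{i(m)}+\sum_m\phi^m,\qquad \phi^m=\zeta_m(\phi-\xi_{i(m)}).
\]
The first sum equals $\xi_i$ in a neighbourhood of $\partial\cS_i$, and we leave it unchanged. If the support of $\zeta_m$ meets two solids, then $\phi^m=0$. Otherwise, with $i=i(m)$, write $\phi^m(t,\eta_iy)=O_i\hat\phi(t,y)$, and replace $\phi^m$ by
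\[
\phi^m_n(t,x)=O_i^n(t)\hat\phi(t,\eta_i^n(t)^{-1}x).
\]
This field is tangent to $\partial\cS_i^n(t)$. For large $n$ it vanishes near the other solids and near $\cC$. Finally,
\[
\partial_t\phi_n^m=O_i^n(\partial_t\hat\phi)(t,(\eta^n_i)^{-1}x)+\omega_i^n\times\phi_n^m-(U_i^n\cdot\nabla)\phi_n^m .
\]
The convergences follow from the continuity of translations and rotations in $L^1$ and from $U_i^n\overset*\rightharpoonup U_i$.
\end{proof}

\section{Existence proofs for the approximate solutions}\label{s:exist}

\subsection{The Faedo--Galerkin scheme and its limit}\label{ss:gal}

\begin{proof}[Proof of Proposition \ref{prop:eps}]
\step{Step 1: Finite-dimensional problem.}
Let $X_k$ be the space of trigonometric vector polynomials of degree at most $k$ on $\T$. We look for $u(t)\in X_k$ and $U(t)\in\cR^N$ such that \eqref{eq:conteps} holds and
\begin{multline}\label{eq:gal}
\int_\T(\rho\partial_tu+(j\cdot\nabla)u)\cdot\phi+\sum_{i\ge1}\int_{\cS_i}\rho_i(\partial_tU_i+(U_i\cdot\nabla)U_i)\cdot\xi_i+\cA(u,U;\phi,\xi)+\cW'[\xi]\\
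=\int_\T(p_\delta(\rho)\dv\phi+\rho g_\cF\cdot\phi)+\sum_{i\ge1}\int_{\cS_i}\rho_ig_\cS\cdot\xi_i
\end{multline}
for all $(\phi,\xi)\in X_k\times\cR^N$. The initial values are $U^\ini$ and the projection of $u_\delta^\ini$ on $X_k$.

Given $(\tilde u,\tilde U)\in C([0,\tau];X_k\times\cR^N)$, integrate $\tilde U$ to obtain the positions and $\chi$. Then solve the linear parabolic equation \eqref{eq:conteps} with velocity $\tilde u$. By maximal regularity, $\rho$ lies in $W^{1,q}_tL^q\cap L^q_tW^{2,q}$ for all $q<\infty$ and depends continuously on $(\tilde u,\tilde U)$. By the maximum principle, $\rho$ has positive upper and lower bounds that depend only on the initial datum, on $\eps$, on $\tau$ and on $\int_0^\tau\|\dv\tilde u\|_\infty$.

Now evaluate everything in \eqref{eq:gal} except $\partial_tu$ and $\partial_tU$ at the given functions. This determines $(\partial_tu,\partial_tU)$, and hence $(u,U)$. For small $\tau$ the resulting map sends a ball around the initial value continuously into a uniformly Lipschitz subset of that ball. Schauder's theorem gives a local solution.

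Test \eqref{eq:gal} with $(u,U)$, and multiply \eqref{eq:conteps} by $H_\delta'(\rho)-|u|^2/2$. This gives
\[
E_\delta(t)+\int_0^t\cA(u,U;u,U)+\int_0^t\!\!\int_\T\Big(\eps H_\delta''(\rho)|\nabla\rho|^2+\frac\chi\eps\Big(\frac{\rho|u|^2}2+\rho H_\delta'(\rho)\Big)\Big)=E_\delta(0)+\mathcal P(t).
\]
Since $H_\delta''\ge2\delta$ and $zH_\delta'\ge p_\delta$, inequality \eqref{eq:eneps} follows. It keeps the solids apart and bounds $U$ and $\int\|u\|_{H^1}^2\,dt$. All norms on $X_k$ are equivalent, so $\rho$ is bounded above and below on bounded time intervals. Thus $u$ is bounded, and the solution is global. By \eqref{eq:conteps}, it satisfies \eqref{eq:enteps}, and it satisfies \eqref{eq:momeps} for $X_k$-valued $\phi$.

\step{Step 2: The limit $k\to\infty$.}
The energy identity bounds $u_k$, $\rho_k$ and $\rho_k^{\beta/2}$ in $L^2_tH^1$, and $\rho_k$ in $L^\infty_tL^\beta$. Hence $\rho_k$ is bounded in $L^{5\beta/3}_{t,x}$ and $\partial_t\rho_k$ is bounded in $L^2_tH^{-1}$. By the Aubin--Lions lemma, $\rho_k\to\rho$ in $L^{\beta+1}_{t,x}$. The positions converge uniformly, so $\chi_k\to\chi$ in every $L^q_{t,x}$ with $q<\infty$.

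The momentum $\rho_ku_k$ is bounded in $L^\infty_tL^{16/9}$, and each of its Fourier coefficients is eventually bounded in $W^{1,1}(0,T)$. So $\rho_ku_k\to\rho u$ in $L^2_tH^{-1}$, which identifies the limit of $\rho_ku_k\otimes u_k$. The limit of $u_k\otimes\nabla\rho_k=\nabla(\rho_ku_k)-\rho_k\nabla u_k$ is identified by the strong convergence of $\rho_k$. The surface terms are pulled back to $\partial\cS_i(0)$, where the traces of $u_k\circ\eta_i^k$ converge weakly.

Thus \eqref{eq:conteps}, \eqref{eq:momeps} and \eqref{eq:enteps} pass to the limit. Lipschitz test functions are reached by density, and \eqref{eq:eneps} follows by lower semicontinuity.
\end{proof}

\subsection{Compactness under a bound for the momentum}\label{ss:comp}

The two remaining limits share most of their proof. We consider a sequence of one of the following kinds.
\begin{itemize}
\item[(A)] Solutions from Proposition \ref{prop:eps}, with $\delta_n=\delta$ fixed and $\eps_n\to0$.
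\item[(B)] Solutions from Proposition \ref{prop:delta}, with $\delta_n\to0$. Here we put $\eps_n=0$ and $\delta=0$.
\end{itemize}
Write $p_n=p_{\delta_n}(\rho_n)$. On every $[0,T]$,
\begin{equation}\label{eq:bounds}
\operatorname*{ess\,sup}_t\Big(\int(\rho_n|u_n|^2+p_n)+\sum_i|U_i^n|\Big)+\int_0^T\Big(\|u_n\|^2_{H^1(\cF^n)}+\sum_i\|u_n-U_i^n\|^2_{L^2(\partial\cS_i^n)}\Big)\le C .
\end{equation}
The $H^1$ bound comes from Lemma \ref{lem:korn}; in case (A) the gradient is controlled by the term $\delta\nabla u$. In case (A) we also have
\begin{equation}\label{eq:boundsA}
\int_0^T\!\!\int_\T\Big(\eps_n|\nabla\rho_n|^2+\sqrt{\eps_n}(|\nabla u_n|^2+|u_n|^2)+\frac{\chi_n}{\eps_n}(\rho_n|u_n|^2+p_n)\Big)+\frac1{\eps_n}\sum_i\int_0^T\!\!\int_{\partial\cS_i^n}|(u_n-U_i^n)\cdot\nu|^2\le C .
\end{equation}

Along a subsequence, $\eta_i^n\to\eta_i$ locally uniformly and $U_i^n\overset*\rightharpoonup U_i$. The limit is a motion, and $\cQ$, $\cC$, $\Gamma_i$ refer to it from now on. Moreover
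\[
\rho_n\overset*\rightharpoonup\rho\text{ in }L^\infty_tL^\gamma,\qquad 1_{\cF^n}u_n\rightharpoonup u,\quad 1_{\cF^n}\nabla u_n\rightharpoonup1_\cF\nabla u\text{ in }L^2_{t,x},
\]
and $\rho=0$ outside $\cQ$. Near a point of $\Gamma_i(t)$, the fields $u_n\circ\eta_i^n$ converge weakly in $L^2_tH^1$ on a fixed one-sided neighbourhood of the boundary. So their traces converge weakly, and $(u-U_i)\cdot\nu=0$ on $\Gamma_i(t)$.

In this subsection we assume that there is $\sigma\in(0,1)$ such that, for every compact $K\subset((0,\infty)\times\R^3)\setminus\cC$ and all large $n$,
\begin{equation}\label{eq:M}
\iint_K\rho_n|u_n||w|\le C_K\|w\|_{L^2(\R;H^\sigma(\R^3))}\qquad\text{for all }w .
\end{equation}
Let $\cQ^\circ=\cQ\cap\{t>0\}$, $\kappa_n=2\mu+\lambda+\delta_n$ and $\kappa=\lim\kappa_n>0$. The first lemma gives both the pressure estimate and Lions' identity for the effective viscous flux \cite{Li}.

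\begin{lemma}\label{lem:flux}
Let $3/q<1-\sigma$ and $1/s=1/2+1/q$. Let $b_n\ge0$ be bounded in $L^\infty_tL^q$, and suppose that locally in $\cQ^\circ$
\[
\partial_tb_n+\dv(b_nu_n)=c_n+\eps_n\Delta\rho_n,\qquad c_n\text{ bounded in }L^2_tL^s .
\]
Then $\iint\zeta p_nb_n\le C_\zeta$ for $0\le\zeta\in C_c^\infty(\cQ^\circ)$. Suppose in addition that $b_n\rightharpoonup\bar b$ and $p_n\rightharpoonup\bar p$ in $L^1_{\rm loc}(\cQ^\circ)$. If $b_n$ is uniformly bounded, or if $b_n=\rho_n$ in case {\rm(A)}, then
\begin{equation}\label{eq:flux}
\lim_n\iint\zeta(p_n-\kappa_n\dv u_n)b_n=\iint\zeta(\bar p-\kappa\dv u)\bar b .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$. After a cut-off, $u$ is bounded in $L^2_tH^1(\R^3)$. The function $f=\zeta b$ satisfies $\partial_tf+\dv(fu)=\tilde c+\dv z$, where $\tilde c$ is bounded in $L^2_tL^s$ and $z=\eps\zeta\nabla\rho$ is $O(\sqrt\eps)$ in $L^2_{t,x}$.

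Let $r_l=2^{-l}$ and $K_l=\nabla\Delta^{-1}(\theta_{r_{l+1}}-\theta_{r_l})$. Then $K_l(x)=2^{2l}K_0(2^lx)$. By Newton's theorem, $K_l$ is smooth and supported in $\{|x|\le r_l\}$. For large $l$, the field $\phi_l=K_l*f$ is a gradient supported in a fixed compact subset of $\cQ^\circ$. It satisfies $\dv\phi_l=\mo f_{r_{l+1}}-\mo f_{r_l}$ and
\[
(\partial_t+u\cdot\nabla)\phi_l=W_l+K_l*\dv z,\qquad
W_l(x)=\int\big((u(x)-u(x-y))\cdot\nabla\big)K_l(y)f(x-y)\,dy+K_l*\tilde c\,(x).
\]
Interpolation between $L^2$ and $L^6$ gives $\|u-u(\cdot-y)\|_{L^{2q/(q-2)}}\le C|y|^{1-3/q}\|u\|_{H^1}$. With Young's inequality we obtain
\[
\|W_l\|_{L^2}+r_l\|\nabla W_l\|_{L^2}\le Cr_l^{1-3/q}\big(\|u\|_{H^1}\|f\|_{L^q}+\|\tilde c\|_{L^s}\big).
\]
Indeed, a derivative of $W_l$ falls either on the kernel or on $u(x)$, and in the second case we use $\|\nabla K_l*f\|_\infty\le Cr_l^{-3/q}\|f\|_{L^q}$. Hence $\|W_l\|_{L^2_tH^\sigma}\le Cr_l^{1-\sigma-3/q}$. Also $\|\phi_l\|_\infty\le Cr_l^{1-3/q}$.

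Test the momentum equation with $\phi=\sum_{l_0\le l<l_1}\phi_l$ and $\xi=0$. This is allowed after a regularization in time. Since $\phi$ is a compactly supported gradient, the viscous term is $\kappa_n\iint\dv u\dv\phi$. The terms with $W_l$ are estimated by \eqref{eq:M}.

In case (A) there are three more terms, namely
\[
\sum_l\rho u\cdot(K_l*\dv z),\qquad \eps u\otimes\nabla\rho:\nabla\phi,\qquad \sqrt\eps(\nabla u:\nabla\phi+u\cdot\phi).
\]
Their integrals are $O(\sqrt\eps)$, uniformly in $l_0$ and $l_1$. This is because $\rho u$ is locally bounded in $L^2_{t,x}$, and the Calder\'on--Zygmund theorem bounds $\phi$ in $L^\infty_tW^{1,q}$ and $\sum K_l*\dv z$ by $C\|z\|_{L^2}$. Therefore
\begin{equation}\label{eq:tail}
\Big|\iint(p-\kappa_n\dv u)\big(\mo f_{r_{l_1}}-\mo f_{r_{l_0}}\big)\Big|\le C\big(r_{l_0}^{1-\sigma-3/q}+\sqrt\eps\big).
\end{equation}
Fix $l_0$ and let $l_1\to\infty$. Fatou's lemma gives the first assertion.

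Under the additional assumptions we may replace $\mo f_{r_{l_1}}$ by $f$ in \eqref{eq:tail}. For $b=\rho$ this uses the first assertion, which bounds $\rho$ in $L^{\beta+1}_{\rm loc}$. For fixed $r$, the functions $\mo{\zeta b_n}_r$ are equicontinuous, so they converge uniformly to $\mo{\zeta\bar b}_r$. Letting $n\to\infty$ and then $l_0\to\infty$ gives \eqref{eq:flux}.
\end{proof}

\begin{lemma}\label{lem:limit}
Suppose that $\rho_n\to\rho$ and $p_n\to p_\delta(\rho)$ in $L^1_{\rm loc}(\cQ^\circ)$. In case {\rm(A)}, suppose also that $\eps_n^{-1}\chi_n\rho_nu_n\to0$ in $L^1((0,T)\times\T)$ for all $T$. Then $\rho_nu_n\rightharpoonup\rho u$. The limit satisfies the momentum equation and the energy inequality of Proposition \ref{prop:delta} in case {\rm(A)}, and those of Definition \ref{def} in case {\rm(B)}.
\end{lemma}

\begin{proof}
Let $K\subset([0,\infty)\times\R^3)\setminus\cC$ be compact. Since $p_n$ and $\rho_n|u_n|^2$ are bounded in $L^\infty_tL^1$, short time intervals contribute uniformly little. So in Steps 1--3 we may assume $K\subset\{t>0\}$. Inside the solids $\cS_i^n$, both quantities vanish in case (B) and tend to zero in $L^1$ in case (A).

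\step{Step 1: The kinetic energy is equi-integrable on $K$.}
By cut-off and reflection in the charts of Lemma \ref{lem:chart}, there is $v_n\ge0$, bounded in $L^2_tH^1(\R^3)$, with $v_n=|u_n|$ on the fluid part of $K$. Let $M\ge1$. The times at which $\|v_n\|_{H^1}^2>M$ have measure at most $C/M$. At the other times,
\[
\|(v_n-M)_+\|_{L^2}\le M^{-2}\|v_n\|_{L^6}^3\le CM^{-1}\|v_n\|_{H^1},\qquad\text{so}\qquad \|(v_n-M)_+\|_{H^\sigma}\le CM^{\sigma-1}\|v_n\|_{H^1}.
\]
On $\{|u_n|>2M\}$ we have $|u_n|\le2(v_n-M)_+$. By \eqref{eq:bounds} and \eqref{eq:M}, the integral of $\rho_n|u_n|^2$ over this part of the fluid in $K$ is at most $CM^{\sigma-1}$. Elsewhere $\rho_n|u_n|^2\le4M^2\rho_n$, and $\rho_n$ is bounded in $L^\gamma$.

\step{Step 2: The pressure near the boundary.}
We use a test function built from the distance, as in \cite{Ku}. Let $\zeta\ge0$ be a cut-off near a point of $\Gamma_i(t)$, let $d=d_i^n$, and take $\phi=\zeta\min\{d/s,1\}\nabla d$ and $\xi=0$. This field vanishes on the solids. For fixed $s$ we obtain
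\[
\frac1s\iint_{\{0<d<s\}}\zeta\Big(p_n+\rho_n(u_n\cdot\nabla d)\big((u_n-U_i^n)\cdot\nabla d\big)-\nabla d\cdot\bS_{\delta_n}(u_n)\nabla d\Big)\le C+o(1)\quad(n\to\infty),
\]
with $C$ independent of $s$. The second term in the bracket is at least $-C\rho_n$. Hence
\[
\limsup_n\iint_{\{0<d<s\}}\zeta p_n\le C(s^{1/2}+s^{1-1/\gamma}).
\]
It follows that $p_n\to p_\delta(\rho)$ in $L^1(K)$.

\step{Step 3: The momentum and the convective term.}
The momentum is bounded in $L^\infty_tL^{2\gamma/(\gamma+1)}$. Its weak limit is $\rho u$ by Egorov's theorem. For $\psi\in C_c^\infty(\cQ^\circ)$, the momentum equation bounds $\int\rho_nu_n\cdot\psi\,dx$ in $W^{1,1}(0,T)$. By density,
\begin{equation}\label{eq:momconv}
\int\rho_nu_n\cdot\psi_n\,dx\to\int\rho u\cdot\psi\,dx\quad\text{in }L^2(0,T)
\end{equation}
whenever $\psi_n$ is bounded and converges to $\psi$ in measure. In particular, $\mo{\zeta\rho_nu_n}_r$ converges strongly in $L^2_{t,x}$ for $\zeta\in C_c^\infty(\cQ^\circ)$ and fixed $r$. So
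\[
\iint\zeta\rho_nu_n\otimes\mo{u_n}_r\to\iint\zeta\rho u\otimes\mo u_r .
\]
By \eqref{eq:M}, replacing $\mo{u_n}_r$ by $u_n$ changes the left-hand side by $O(r^{1-\sigma})$. The same holds on the right, since \eqref{eq:M} passes to the limit by lower semicontinuity. Together with Step 1, this gives $\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u$ weakly in $L^1(K)$.

\step{Step 4: The momentum equation.}
Given a test pair for the limit motion, use $(\phi_n,\xi)$ from Lemma \ref{lem:test}. The pressure and convective terms involve only $\mathbb D(\phi_n)$, which vanishes near $\cC$. They converge by Steps 2 and 3. The term with $\partial_t\phi_n$ converges by \eqref{eq:momconv} and Lemma \ref{lem:test}(3). The viscous and force terms converge by weak convergence. The friction terms are supported away from $\cC$, where the traces converge weakly. The term $\mathcal I(\xi)$ is affine in $(h_i',\omega_i)$ with convergent coefficients.

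In case (A), the penalization of the normal velocity vanishes by Lemma \ref{lem:test}(1). The remaining terms containing $\eps_n$ tend to zero by \eqref{eq:boundsA} and the assumption of the lemma. For instance, $\|\eps_nu_n\otimes\nabla\rho_n\|_{L^1}\le C\eps_n^{1/4}$. The term $\cW'[\xi]$ converges because the solids stay uniformly apart. In case (B), $\cW'[\xi]=0$ for large $n$ by the last statement of Lemma \ref{lem:test}.

\step{Step 5: The energy inequality.}
The initial energies and $\mathcal P$ converge. After integration against a nonnegative function of time, the energy is weakly lower semicontinuous. The dissipation is weakly lower semicontinuous on compact subsets of $\cQ$ and of $\bigcup_t\{t\}\times\Gamma_i(t)$, and we exhaust these sets. Nonnegative terms that do not appear in the limit are dropped.
\end{proof}

\subsection{Vanishing dissipation and the limiting system}

\begin{proof}[Proof of Proposition \ref{prop:delta}]
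We are in case (A), and $\cC=\emptyset$ by the bound on $\cW$. The momentum is bounded in $L^\infty_tL^{16/9}$, and $H^{1/4}\subset L^{16/7}$. So \eqref{eq:M} holds with $\sigma=1/4$.

\step{Step 1: Continuity equation and loss of mass.}
Locally in $\cQ$, equation \eqref{eq:conteps} makes $\rho_n$ compact in $L^2_tH^{-1}$. Hence $\rho_nu_n\rightharpoonup\rho u$ there, and the limit solves the continuity equation in $\cQ$ with datum $\rho_\delta^\ini$. Since $\rho\in L^\infty_tL^\beta$, equation \eqref{eq:DL} and Lemma \ref{lem:ext} give \eqref{eq:ren}. In particular, $\int\rho(t)=\int\rho_\delta^\ini$.

On the other hand, $\int\rho_n(t)=\int\rho_n(0)-M_n(t)$, where $M_n(t)=\eps_n^{-1}\int_0^t\int\chi_n\rho_n$ is nondecreasing. Thus $\int_0^TM_n\to0$ for every $T$, and so $M_n(T)\to0$ for every $T$. By \eqref{eq:boundsA},
\[
\eps_n^{-1}\int_0^T\!\!\int\chi_n\rho_n|u_n|\le CM_n(T)^{1/2}\to0 .
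\]

\step{Step 2: Strong convergence of the density.}
Apply Lemma \ref{lem:flux} with $b_n=\rho_n$ and $q=8$. It bounds $\rho_n$ in $L^{\beta+1}_{\rm loc}(\cQ^\circ)$ and gives, for $\zeta\ge0$,
\[
\kappa\iint\zeta\big(\ov{\rho\dv u}-\rho\dv u\big)=\lim_n\iint\zeta\big(p_\delta(\rho_n)-p_\delta(\rho)\big)(\rho_n-\rho)\ge0 .
\]
The two sides of \eqref{eq:enteps} differ by a nonnegative measure, which is locally bounded uniformly in $n$. So $B(\rho_n)$ is locally compact in $L^2_tH^{-1}$, and we can pass to the limit in \eqref{eq:enteps}. Subtract \eqref{eq:DL} for $B(\rho)$. Then $D=\ov{B(\rho)}-B(\rho)\ge0$ satisfies
\[
\partial_tD+\dv(Du)\le0\quad\text{in }\cQ,\qquad D(0)=0 .
\]
Lemma \ref{lem:ext} gives $D=0$. By strict convexity, $\rho_n\to\rho$ in measure. Hence $p_n\to p_\delta(\rho)$ in $L^1_{\rm loc}(\cQ^\circ)$, and Lemma \ref{lem:limit} completes the proof.
\end{proof}

\section{Proof of the main result}\label{s:main}

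It remains to let $\delta\to0$. The bound \eqref{eq:M} will come from the following proposition, which is proved at the end of the section.

\begin{proposition}\label{prop:key}
Let $\gamma>1$ and $L\ge1$. Let $\varrho\ge0$, $c$, $j$, matrix fields $\bA\in L^1$ and $\bB\in L^2$, and a vector measure $f$ be supported in the ball of radius $L$ in $\R\times\R^3$. Assume that, for a vector field $w$,
\[
\partial_t\varrho+\dv j=c,\qquad \partial_t(\varrho w)+\dv\bA=\dv\bB+f\qquad\text{in }\mathcal D'(\R^4).
\]
Assume also that, for some function $\Lambda$,
\begin{gather}
|j|+|c|\le\sqrt\varrho\,\Lambda,\qquad \operatorname*{ess\,sup}_t\int(\Lambda^2+\varrho+\varrho|w|^2)\,dx\le L,\qquad \|\bB\|_{L^2}+|f|(\R^4)\le L,\label{eq:key1}\\
\sym\bA\ge L^{-1}(\varrho w\otimes w+\varrho^\gamma\I).\label{eq:key2}
\end{gather}
Then, for every $\sigma>11/(8\gamma+2)$,
\[
\big\|\varrho|w|\big\|_{L^2(\R;H^{-\sigma}(\R^3))}\le C(L,\gamma,\sigma).
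\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We are in case (B). Since $\gamma>9/8$, we can fix $\sigma$ with $11/(8\gamma+2)<\sigma<1$.

\step{Step 1: The momentum bound.}
It suffices to prove \eqref{eq:M} near each $(t_0,x_0)\notin\cC$ with $t_0>0$. Near a point inside a solid, $\rho_n=0$ for large $n$. Let $x_0\in\Gamma_i(t_0)$, and take the chart $\Phi$ of Lemma \ref{lem:chart} at $\eta_i(t_0)^{-1}x_0$. We drop the index $n$ and set
\[
Z(t,x)=\Phi(\eta_i(t)^{-1}x),\qquad G=\nabla Z,\qquad J=|\det G|^{-1}.
\]
The functions $Z$ and $G$ are Lipschitz in $(t,x)$ and $G^{-1}$ is bounded, uniformly in $n$. Moreover $\partial_tZ=-GU_i$.

Let $\zeta(t,z)\in[0,1]$ be the square of a smooth function and equal to $1$ near $(t_0,0)$. We take its support so small that the corresponding region stays away from $t=0$ and from the other solids. On $\{z_3>0\}$ define, as functions of $(t,z)$,
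\begin{gather*}
\varrho=\zeta J\rho,\qquad w=Gu,\qquad v=G(u-U_i),\qquad j=\varrho v,\qquad c=J\rho(\partial_t\zeta+v\cdot\nabla\zeta),\\
\bA=\varrho w\otimes v+\zeta Jp_\delta(\rho)GG^\top,\qquad \bB=\zeta JG\,\bS_\delta(u)\,G^\top .
\end{gather*}
Test the continuity equation with $(\zeta\psi)(t,Z)$. This gives
\[
\iint_{z_3>0}(\varrho\partial_t\psi+j\cdot\nabla\psi+c\psi)=0\qquad\text{for all }\psi\in C_c^\infty(\R^4).
\]

Next let $\psi\in C_c^\infty(\R^4;\R^3)$ with $\psi_3=0$ on $\{z_3=0\}$. Since $G\nu$ is parallel to $e_3$, the field $\phi=G^\top(\zeta\psi)(t,Z)$ is tangent to $\partial\cS_i(t)$. So $(\phi,0)$ is a test pair. The terms in which no derivative falls on $\psi$, including friction and the force, are bounded by \eqref{eq:bounds}. Hence
\[
\Big|\iint_{z_3>0}\big(\varrho w\cdot\partial_t\psi+(\bA-\bB):\nabla\psi\big)\Big|\le C\|\psi\|_\infty .
\]

Let $\Pi=\operatorname{diag}(1,1,-1)$. Extend $\varrho$ and $c$ evenly in $z_3$. Extend $w$ and $j$ by the rule $w(\Pi z)=\Pi w(z)$, and $\bA$ and $\bB$ by the rule $\bA(\Pi z)=\Pi\bA(z)\Pi$. Testing the extended fields with an arbitrary $\psi$ amounts to testing the original ones with $\psi(z)+\Pi\psi(\Pi z)$, whose third component vanishes on $\{z_3=0\}$. So both equations of Proposition \ref{prop:key} hold in $\R^4$, with $f$ a measure of bounded mass.

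The bounds \eqref{eq:key1} follow from \eqref{eq:bounds} and $|\partial_t\zeta|+|\nabla\zeta|\le C\sqrt\zeta$. Since $v-w$ is bounded and $\gamma>1$, for unit vectors $e$ we have
\[
e\cdot\bA e\ge\tfrac12\varrho(w\cdot e)^2-C\varrho+C^{-1}\varrho^\gamma\ge\tfrac12\varrho(w\cdot e)^2+(2C)^{-1}\varrho^\gamma-C' .
\]
Adding $C'\I$ to both $\bA$ and $\bB$ on a ball that contains the supports, we obtain \eqref{eq:key2}. Thus $\varrho|w|$ is bounded in $L^2_tH^{-\sigma}$.

For a nonnegative $z\in L^1\cap H^{-\sigma}$ and $0\le\psi\in H^\sigma$, mollification and Fatou's lemma give $\int z\psi\le\|z\|_{H^{-\sigma}}\|\psi\|_{H^\sigma}$. Since $0<\sigma<1$, taking the modulus, multiplying by a Lipschitz cut-off and making a bi-Lipschitz change of variables are bounded operations on $H^\sigma$. This proves \eqref{eq:M} near $(t_0,x_0)$.

If $x_0\in\cF(t_0)$, the same argument applies with $Z=x-x_0$, with $U_i$ replaced by $0$, and without reflection.

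\step{Step 2: The pressure estimate.}
Fix $q\ge\gamma$ with $3/q<1-\sigma$, and let $b(z)=(1+z)^{\gamma/q}-1$. By \eqref{eq:DL}, Lemma \ref{lem:flux} applies to $b_n=b(\rho_n)$. So $p_nb(\rho_n)$ is bounded in $L^1_{\rm loc}(\cQ^\circ)$. Consequently $\rho_n^\gamma$ is locally equi-integrable, and $\delta_n(\rho_n^2+\rho_n^\beta)\to0$ in $L^1_{\rm loc}(\cQ^\circ)$.

\step{Step 3: Oscillations of the density.}
This step and the next follow Feireisl's method \cite{F01,FNP}. Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. All functions are extended by zero outside the respective fluid domains, and norms are taken over $(0,T)\times\Omega$. We write $\ov{T_k}$ for $\ov{T_k(\rho)}$. By \eqref{eq:flux} with $b_n=T_k(\rho_n)$,
\begin{equation}\label{eq:Dk}
\kappa\big(\ov{T_k(\rho)\dv u}-\ov{T_k}\dv u\big)=a\big(\ov{\rho^\gamma T_k(\rho)}-\ov{\rho^\gamma}\;\ov{T_k}\big)\ge a\,\ov{|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}}\quad\text{in }\cQ .
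\end{equation}
For the inequality we used
\[
(y^\gamma-z^\gamma)(T_k(y)-T_k(z))\ge|T_k(y)-T_k(z)|^{\gamma+1},\qquad \ov{\rho^\gamma}\ge\rho^\gamma,\qquad \ov{T_k}\le T_k(\rho).
\]
Put $o_k=\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}}$, so that $\|\ov{T_k}-T_k(\rho)\|_{L^{\gamma+1}}\le o_k$. The integral of the left-hand side of \eqref{eq:Dk} equals $\kappa\lim_n\iint(T_k(\rho_n)-\ov{T_k})\dv u_n$. It is at most $Co_k$ by \eqref{eq:bounds}. Hence $o_k^{\gamma+1}\le Co_k$, and $\sup_ko_k<\infty$. Since also $\|\ov{T_k}-\rho\|_{L^1}+\|T_k(\rho)-\rho\|_{L^1}\le Ck^{1-\gamma}$ and $\gamma+1>2$, interpolation gives
\begin{equation}\label{eq:L2}
\ov{T_k}-T_k(\rho)\to0\quad\text{in }L^2\text{ as }k\to\infty .
\end{equation}

\step{Step 4: The renormalized equation and strong convergence.}
By \eqref{eq:ren}, $T_k(\rho_n)$ is locally compact in $L^2_tH^{-1}$. Therefore
\[
\partial_t\ov{T_k}+\dv(\ov{T_k}u)=\ov{(T_k(\rho)-\rho T_k'(\rho))\dv u}\quad\text{in }\cQ,\qquad \ov{T_k}(0)=T_k(\rho^\ini).
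\]
Apply \eqref{eq:DL} with $b\in C^1$ constant on $[M,\infty)$. The $L^1$ norm of the resulting right-hand side is at most
\[
C\limsup_n\big\|T_k(\rho_n)1_{\{\rho_n>k\}}\big\|_{L^2(\{\ov{T_k}\le M\})}.
\]
The function in this norm is $O(k^{1-\gamma})$ in $L^1$. On $\{\ov{T_k}\le M\}$, the upper limit of its $L^{\gamma+1}$ norm is at most $2o_k+CM$. So the right-hand side tends to zero as $k\to\infty$, and \eqref{eq:ren} holds in $\cQ$ for such $b$. It extends to all $b\in\mathcal B$ by using $b(z+s)-b(s)$, and to $[0,\infty)\times\R^3$ by Lemma \ref{lem:ext}.

Let $L_k(z)=z\int_1^zT_k(y)y^{-2}\,dy$. It satisfies $zL_k'-L_k=T_k$, and it is the sum of a linear function and a function $b_k\in\mathcal B$. Integrate \eqref{eq:ren} with $b=b_k$ in space, both for $\rho_n$ and for $\rho$, and subtract. The linear part does not affect $\ov{L_k(\rho)}-L_k(\rho)$. So for a.e.\ $\tau$, by \eqref{eq:Dk},
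\[
\int\big(\ov{L_k(\rho)}-L_k(\rho)\big)(\tau)=\int_0^\tau\!\!\int\big(T_k(\rho)\dv u-\ov{T_k(\rho)\dv u}\big)\le\int_0^\tau\!\!\int\big(T_k(\rho)-\ov{T_k}\big)\dv u .
\]
The last term tends to zero by \eqref{eq:L2}. For $k\ge1$ we have $|L_k(z)-B(z)|\le B(z)1_{\{z>k\}}$, and $\rho_n$ is bounded in $L^\infty_tL^\gamma$. We conclude that $\ov{B(\rho)}=B(\rho)$. Thus $\rho_n\to\rho$ in measure. By Step 2, $p_n\to a\rho^\gamma$ in $L^1_{\rm loc}(\cQ^\circ)$.

\step{Step 5: Conclusion.}
Lemma \ref{lem:limit} gives \eqref{eq:weak} and \eqref{eq:energy}. It also gives $\rho_nu_n\rightharpoonup\rho u$, and hence \eqref{eq:ren} for $b(z)=z$. The velocities $U_i$ are bounded on $[0,1]$ in terms of the data, and the solids are initially apart. This yields $T_*$.
\end{proof}

It remains to prove Proposition \ref{prop:key}. We start with a version of Serre's inequality \cite{Se} that tolerates the divergence of an $H^{1/2}$ field. The use of the Brenier map is taken from \cite{Se}.

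\begin{lemma}\label{lem:serre}
Let $A\in L^1$ and $\Sigma\in H^{1/2}$ be matrix fields on $\R^3$, and let $F$ be a vector measure, all supported in a ball of radius $R$. Assume $\sym A\ge0$ and $\dv A=\dv\Sigma+F$. Then, for $0<r\le1/2$,
\[
\int\big(\det\sym\mo A_r\big)^{1/2}\le C_R\big(|F|(\R^3)+|\log r|^{1/2}\|\Sigma\|_{H^{1/2}}\big)^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $D=(\det\sym\mo A_r)^{1/2}$ and $I=\int D$. We may assume $I>0$. By the theorems of Brenier \cite{Br} and McCann \cite{Mc}, there is a convex function $\Psi$ on $\R^3$ with $|\nabla\Psi|\le1$ whose gradient maps $D\,dx/I$ to the uniform probability on the unit ball $B_1$. The absolutely continuous part of its Hessian has determinant $|B_1|D/I$ a.e.\ on $\{D>0\}$.

The singular part of the Hessian is nonnegative. Moreover $X:Y\ge3(\det X\det Y)^{1/3}$ for nonnegative symmetric matrices. Hence
\[
3|B_1|^{1/3}I^{2/3}\le\int\mo A_r:d\nabla^2\Psi=\int\Sigma:\nabla\mo Y_r-\int\mo F_r\cdot\nabla\Psi .
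\]
Here $Y$ is $\nabla\Psi$ multiplied by a fixed cut-off equal to $1$ within distance $1$ of the ball.

By convexity, $Y$ is bounded in $BV\cap L^\infty$ by a constant depending only on $R$. So $\|Y(\cdot+h)-Y\|_{L^2}^2\le C\min\{|h|,1\}$ and $\|\nabla\mo Y_r\|_{L^2}^2\le C/r$. Therefore
\[
\|\mo Y_r\|_{H^{1/2}}^2\le C+C\int_{\R^3}\min\{|h|^2/r,\,|h|,\,1\}\frac{dh}{|h|^4}\le C|\log r| .
\]
The lemma follows from $|\int\Sigma:\nabla\mo Y_r|\le C\|\Sigma\|_{H^{1/2}}\|\mo Y_r\|_{H^{1/2}}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Constants depend only on $L$, $\gamma$ and $\sigma$.

\step{Step 1: Averaging along lines.}
For $|V|\le1$ and $|e|=1$, Young's inequality gives
\[
|e\cdot(\varrho w\otimes V)e|\le\varrho|w\cdot e|\le(2L)^{-1}\big(\varrho(w\cdot e)^2+\varrho^\gamma\big)+C .
\]
Add $C\I$ to both $\bA$ and $\bB$ on the ball of radius $L$. We may then assume
\begin{equation}\label{eq:pos}
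\sym(\bA-\varrho w\otimes V)\ge(2L)^{-1}(\varrho w\otimes w+\varrho^\gamma\I)\qquad\text{for all }|V|\le1 .
\end{equation}
Define
\[
A_V(y)=\int(\bA-\varrho w\otimes V)(t,y+Vt)\,dt,\qquad \Sigma_V(y)=\int\bB(t,y+Vt)\,dt .
\]
Testing the second equation with functions of $x-Vt$ gives $\dv A_V=\dv\Sigma_V+F_V$, where $|F_V|(\R^3)\le L$. All three objects are supported in $\{|y|\le2L\}$.

Let a hat denote the Fourier transform in space. Then $\hat\Sigma_V(\xi)=\int e^{itV\cdot\xi}\hat\bB(t,\xi)\,dt$. Integrate first over the planes $V\cdot\xi=\tau$, and then use Plancherel's theorem in time:
\[
\int_{|V|\le1}|\hat\Sigma_V(\xi)|^2\,dV\le\frac\pi{|\xi|}\int_\R\Big|\int e^{it\tau}\hat\bB(t,\xi)\,dt\Big|^2d\tau=\frac{2\pi^2}{|\xi|}\int|\hat\bB(t,\xi)|^2\,dt .
\]
Also $\|\Sigma_V\|_{L^2}\le C\|\bB\|_{L^2}$. We can therefore fix $V$ with $\|\Sigma_V\|_{H^{1/2}}\le C$.

\step{Step 2: The determinant estimate.}
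For $0<r\le1/2$ put
\[
R(t,y)=\mo\varrho_r(t,y+Vt),\qquad K(t,y)=\mo{\varrho|w|^2}_r(t,y+Vt),
\]
\[
P(y)=\int R^\gamma\,dt,\qquad \mathcal E(y)=\int K\,dt .
\]
By \eqref{eq:key1}, $K\le Cr^{-3}$ and $\int\mathcal E\le C$. By \eqref{eq:pos} and Jensen's inequality, $\sym\mo{A_V}_r\ge(2L)^{-1}(X+P\I)$, where $X\ge0$ has trace $\mathcal E$. Since $\det(X+P\I)\ge\mathcal EP^2$, Lemma \ref{lem:serre} gives
\begin{equation}\label{eq:EP}
\int\mathcal E^{1/2}P\,dy\le C|\log r|^{3/4}.
\end{equation}

\step{Step 3: High densities persist along the lines.}
The first equation gives $\partial_tR=\big(\mo c_r-\dv\mo{j-\varrho V}_r\big)(t,y+Vt)$. We use $|j-\varrho V|+|c|\le\sqrt\varrho(\Lambda+\sqrt\varrho)$, the bound $|\nabla\theta|\le C\sqrt\theta$ and the Cauchy--Schwarz inequality. They give
\[
|\partial_tR|\le Cr^{-4}(r^3R)^{1/2}=Cr^{-5/2}R^{1/2}.
\]
As $R$ has compact support in time,
\begin{equation}\label{eq:persist}
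\sup_tR^{\gamma+1/2}\le C\int R^{\gamma-1/2}|\partial_tR|\,dt\le Cr^{-5/2}P(y).
\end{equation}

\step{Step 4: Conclusion.}
Let $M>0$. On $\{R>M\}$ we have $R^2\le M^{3/2-2\gamma}R^{\gamma+1/2}R^\gamma$. So \eqref{eq:persist} gives
\[
\int_{\{R>M\}}R^2\,dt\le Cr^{-5/2}M^{3/2-2\gamma}P^2 .
\]
Using $K\le Cr^{-3}$, we deduce
\[
\int_{\{R>M\}}RK\,dt\le\mathcal E^{1/2}\Big(\int_{\{R>M\}}R^2K\,dt\Big)^{1/2}\le Cr^{-11/4}M^{3/4-\gamma}\mathcal E^{1/2}P .
\]
Now $\mo{\varrho|w|}_r^2\le\mo\varrho_r\mo{\varrho|w|^2}_r$. Integrating in $y$ and using \eqref{eq:EP}, we obtain
\[
\|\mo{\varrho|w|}_r\|^2_{L^2(\R^4)}\le\iint RK\le CM+Cr^{-11/4}M^{3/4-\gamma}|\log r|^{3/4}.
\]
The choice $M=r^{-11/(4\gamma+1)}$ yields
\[
\|\mo{\varrho|w|}_r\|^2_{L^2(\R^4)}\le Cr^{-11/(4\gamma+1)}|\log r|^{3/4}.
\]
Since $\hat\theta$ is bounded away from zero near the origin, $\|z\|^2_{H^{-\sigma}}\le C\sum_{l\ge1}2^{-2\sigma l}\|\mo z_{2^{-l}}\|^2_{L^2}$. Apply this to $z=\varrho|w|$ and integrate in time. The series converges when $2\sigma>11/(4\gamma+1)$.
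\end{proof}

\end{document}
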